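\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\OCA}{\mathsf{OCA}}
\newcommand{\MA}{\mathsf{MA}}

\begin{document}

\title{Coherent Iterations and the Continuum under the Open Coloring Axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We introduce coherent iterations, an analogue for finite support iterations of
coherent adequate sets of side conditions. As an application we determine the
values of the continuum which are compatible with the open coloring axiom of
Abraham, Rubin, and Shelah. They are exactly the cardinals of cofinality at
least $\omega_2$. No large cardinals are needed, and $\MA_{\omega_1}$ holds in
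our models.
\end{abstract}

\maketitle

Abraham, Rubin, and Shelah \cite{ARS} introduced the following axiom, which we
denote by $\OCA$. Let $X$ be a second countable Hausdorff space of size
$\omega_1$, and let $O_0,\ldots,O_{m-1}$ be symmetric open subsets of
$X \times X$ which cover all pairs of distinct points. Then $X$ is a countable
union of homogeneous sets, where $H$ is \emph{homogeneous} if a single $O_e$
contains all pairs of distinct points of $H$. They proved that $\OCA$ is
consistent with Martin's axiom and that the two together imply
$2^\omega = \omega_2$, and they asked whether $\OCA$ alone allows a larger
continuum. Moore \cite{moore} showed that $2^\omega = \omega_2$ also follows
from $\OCA$ together with the axiom of the same name due to
Todor\v cevi\'c \cite{todor}.

The difficulty is that the posets which add homogeneous sets are made c.c.c.\
by a diagonalization which uses CH. Gilton and Neeman \cite{GN} overcame this
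for one further value. They obtained $\OCA$ with $2^\omega = \omega_3$, along
with the forcing axiom for Knaster posets of size $\omega_1$ and $\omega_2$
many dense sets. Their work leaves open which other values are possible, and
whether $\MA_{\omega_1}$ is already enough for the bound proved in \cite{ARS}.
We answer both questions.

\begin{mainthm}
Assume GCH. Let $\kappa$ be a cardinal with $\cf(\kappa) \ge \omega_2$, and
assume $\Box_\lambda$ for every singular $\lambda < \kappa$ with
$\cf(\lambda) \le \omega_1$. Then there is a cofinality preserving forcing
extension in which:
\begin{enumerate}
\item $\OCA$ holds;
\item for every c.c.c.\ poset of size at most $\omega_1$ and every family of
fewer than $\kappa$ dense sets, some filter meets them all; in particular,
$\MA_{\omega_1}$ holds;
\item $2^\omega = 2^{\omega_1} = \kappa$.
\end{enumerate}
\end{mainthm}

The hypotheses hold in $L$ for every $\kappa$ of cofinality at least
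$\omega_2$, singular or regular. The restriction on $\kappa$ is necessary,
since $\OCA$ implies $\cf(2^\omega) \ge \omega_2$ (Proposition 5.2). By
\cite{ARS}, (2) cannot be improved to full Martin's axiom when
$\kappa > \omega_2$.

Our method parallels the idea of a coherent adequate set, which Krueger
\cite{krueger} used to force $\Box_{\omega_1}$ with finite conditions. There
the overlap of any two models is tightly controlled, and the working part of a
condition is copied along isomorphisms between models. We make corresponding
demands on the memories of an iteration of arbitrary size. Two memories
intersect in a countable union of memories, and the iterands are copies of
only $\omega_1$ many names. Such an iteration can add any number of reals, and
yet it allows the diagonalization for which CH was needed.

\bigskip

We assume familiarity with finite support iterations, but no results about
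adequate sets are needed. The amalgamation in Section 3 resembles
Propositions 3.6 and 4.4 of \cite{krueger}. Preassignments of colors and the
posets $\q(\chi,f)$ come from \cite{AS} and \cite{ARS}, and iterations with
restricted memory from Shelah \cite{shelah}. Reusing isomorphic names, and
counting their overlaps in place of counting reals, are ideas of Gilton and
Neeman \cite{GN}. They construct highly symmetric names for preassignments in
advance. We instead choose preassignments by compactness, with no symmetry at
all, and afterwards discard all but $\omega_1$ many isomorphism classes. A
preliminary forcing decides which classes are kept. Lemma 1.2 is a variant of
the constructions of Jensen matrices \cite{FM} and high Davies trees
\cite{soukup}, \cite{BDMY}. Our frames are related to cofinal Kurepa families,
for which see \cite{walks} and \cite{basak}.

\section{Adequate Frames}

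From now until the end of the proof of the Main Theorem, we assume its
hypotheses. In particular, $\mu^{\omega_1} = \mu$ whenever
$\cf(\mu) \ge \omega_2$. This section constructs the family of sets from which
memories will be taken.

\begin{definition}
A \emph{frame} is a sequence $\langle X_\xi : \xi < \kappa \rangle$ of sets of
size at most $\omega_1$ such that:
\begin{enumerate}
\item $\xi \in X_\xi \subseteq \xi+1$;
\item if $\eta \in X_\xi$ then $X_\eta \subseteq X_\xi$;
\item every subset of $\kappa$ of size at most $\omega_1$ is contained in some
$X_\xi$.
\end{enumerate}
The frame is \emph{adequate} if for all $\xi$ and $\eta$ there is a countable,
possibly empty, set $z$ such that
$X_\xi \cap X_\eta = \bigcup_{\zeta \in z} X_\zeta$.
\end{definition}

We begin with a weaker object. Consider a function $c$ on an ordinal such that
$\xi \in c(\xi) \subseteq \xi+1$ and $|c(\xi)| \le \omega_1$ for all $\xi$. A
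set $D$ is \emph{full} if each subset of $D$ of size at most $\omega_1$ is
contained in $c(\xi)$ for some $\xi \in D$. A set is \emph{tame} if it is a
union of at most $\omega_1$ full sets. Both properties persist when values of
$c$ are enlarged. The union of an increasing sequence of full sets is tame,
and it is full if the length of the sequence has cofinality at least
$\omega_2$.

\begin{lemma}
There is such a function $c$ on $\kappa$ for which $\kappa$ is full and every
$\xi < \kappa$ is tame.
\end{lemma}

\begin{proof}
By induction on cardinals $\lambda$ with $\omega_2 \le \lambda \le \kappa$, we
define $c \restriction \lambda$ so that every $\xi \le \lambda$ is tame, and
$\lambda$ is full if $\cf(\lambda) \ge \omega_2$. For $\xi < \omega_2$ let
$c(\xi) = \xi+1$. A limit cardinal is an increasing union of successor
cardinals, so there is nothing to do at limits.

Suppose that $c \restriction \lambda$ is defined and $\lambda < \kappa$. For
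$\beta < \lambda^+$ let
$B_\beta = [\lambda \cdot \beta, \lambda \cdot (\beta+1))$. Begin by
translating $c \restriction \lambda$ to each $B_\beta$. Then every initial
segment of $B_\beta$, including $B_\beta$ itself, is tame.

We will enlarge $c$ at most twice at each point of
$\lambda^+ \setminus \lambda$, by the following operation. Suppose that the
order type of $E$ is an infinite cardinal $\mu$, and we are given at most
$\mu$ sets, each of size at most $\omega_1$ and bounded below $\sup(E)$.
Recursively assign to these sets distinct points of $E$ above them, and add
each set to the value of $c$ at its point. We call this \emph{covering} the
sets on $E$.

First cover $[\lambda^+]^{\le \omega_1}$ on $\lambda^+ \setminus \lambda$.
This makes $\lambda^+$ full. It remains to make $\lambda \cdot \beta$ tame
whenever $\beta < \lambda^+$ and $\cf(\beta) \ge \omega_2$, since tameness of
all ordinals below $\lambda^+$ then follows by induction.

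Assume that $\cf(\lambda) \ge \omega_2$. For each $\beta \ge 1$ cover
$[\lambda \cdot (\beta+1)]^{\le \omega_1}$ on $B_\beta$. Then each
$\lambda \cdot (\beta+1)$ is full, and hence so is $\lambda \cdot \beta$ when
$\cf(\beta) \ge \omega_2$.

Assume now that $\cf(\lambda) \le \omega_1$. Fix a $\Box_\lambda$-sequence
$\langle C_\beta \rangle$, and an increasing sequence
$\langle \lambda_k : k < \cf(\lambda) \rangle$ of regular cardinals cofinal in
$\lambda$ with $\lambda_0 \ge \omega_2$. For $\gamma < \lambda^+$ let
$$
E_{\gamma,k} = \{ \lambda \cdot \gamma + \xi :
\lambda_k \le \xi < \lambda_k \cdot 2 \}.
$$
Write $\lambda \cdot (\gamma+1)$ as an increasing union of sets
$Y_{\gamma,k}$, for $k < \cf(\lambda)$, where $|Y_{\gamma,k}| \le \lambda_k$
and $E_{\gamma,k} \subseteq Y_{\gamma,k}$. Whenever $\beta$ is a limit ordinal
and $\ot(C_\beta) \le \lambda_k$, let
$J_{\beta,k} = \bigcup_{\gamma \in C_\beta} Y_{\gamma,k}$. This is a subset of
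$\lambda \cdot \beta$ of size at most $\lambda_k$. Cover
$[J_{\beta,k}]^{\le \omega_1}$ on $E_{\beta,k}$.

Let $\cf(\beta) \ge \omega_2$. Then $\ot(C_\beta) < \lambda$, so $J_{\beta,k}$
is defined for all large $k$, and these sets have union
$\lambda \cdot \beta$. Each of them is full. For by coherence, a subset of
$J_{\beta,k}$ of size at most $\omega_1$ is contained in $J_{\gamma,k}$ for
some limit point $\gamma < \beta$ of $C_\beta$. Hence it is contained in
$c(\xi)$ for some $\xi \in E_{\gamma,k} \subseteq J_{\beta,k}$.
\end{proof}

\begin{proposition}
There exists an adequate frame.
\end{proposition}

\begin{proof}
Fix $c$ as in Lemma 1.2. We define $X_\xi \supseteq c(\xi)$ by recursion, so
(3) of Definition 1.1 will hold because $\kappa$ is full.

Write $\xi$ as a union of at most $\omega_1$ full sets $D_k$, and let
$U_k = \bigcup_{\eta \in D_k} X_\eta$. Any subset of $U_k$ of size at most
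$\omega_1$ is contained in $X_\zeta$ for some $\zeta \in D_k$. To see this,
cover it by sets $X_\eta$ for at most $\omega_1$ many $\eta \in D_k$, and
choose $\zeta \in D_k$ with all these $\eta$ in $c(\zeta)$.

Let $y_0 = c(\xi) \cap \xi$. Given $y_n$, choose for each $k$ some
$\zeta(k,n) \in D_k$ with $y_n \cap U_k \subseteq X_{\zeta(k,n)}$, and let
$y_{n+1} = y_n \cup \bigcup_k X_{\zeta(k,n)}$. Define
$X_\xi = \{ \xi \} \cup \bigcup_n y_n$. Then for each $k$,
$$
X_\xi \cap U_k = \bigcup_{n < \omega} X_{\zeta(k,n)}.
$$
As the sets $U_k$ cover $\xi$, (2) of Definition 1.1 follows. If $\eta < \xi$,
choose $k$ with $\eta \in D_k$. Then
$X_\xi \cap X_\eta = \bigcup_n (X_{\zeta(k,n)} \cap X_\eta)$. All indices on
the right are below $\xi$, so adequacy follows by induction.
\end{proof}

Fix an adequate frame. By a \emph{submodel} we mean a countable elementary
substructure of some large $H(\theta)$ which contains the frame, and also
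whichever iteration and family of names is under discussion.

Let $M$ be a submodel, and suppose that $a \in X_\xi$ for some
$\xi \in M \cap \kappa$. We write $a^M$ for the least such $\xi$.

\begin{lemma}
If $\xi \in M \cap \kappa$ and $a \in X_\xi$, then $a^M \in X_\xi$.
\end{lemma}

\begin{proof}
Choose a countable $z \in M$ with
$X_{a^M} \cap X_\xi = \bigcup_{\zeta \in z} X_\zeta$. Then $z \subseteq M$.
Fix $\zeta \in z$ with $a \in X_\zeta$. Since $\zeta \in X_{a^M}$ we have
$\zeta \le a^M$, so $\zeta = a^M$ by minimality. Hence $a^M \in X_\xi$.
\end{proof}

\section{Coherent Iterations}

A \emph{complex} is a nonempty family of finite subsets of $\omega_1$ which is
closed under subsets, ordered by reverse inclusion. All of our iterands are
complexes. Every object which we name is coded as a subset of a fixed ground
model set of size at most $\omega_1$, and we use nice names for such subsets.

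A \emph{coordinate} is a pair $(\sigma,\xi) \in \omega_2 \times \kappa$. We
call $\sigma$ its \emph{row} and $\xi$ its \emph{column}. Let
$(\tau,\eta) \preceq (\sigma,\xi)$ if $\tau \le \sigma$ and $\eta \in X_\xi$.
This is a well-founded partial order in which every coordinate has at most
$\omega_1$ predecessors. For a set $I$ of coordinates and any coordinate $i$,
let $I_i = \{ j \in I : j \prec i \}$. A set $A \subseteq I$ is \emph{closed}
if $I_i \subseteq A$ for all $i \in A$. For $p \subseteq I \times \omega_1$,
let $p(i) = \{ \alpha : (i,\alpha) \in p \}$ and
$p \restriction A = p \cap (A \times \omega_1)$. The \emph{support} of $p$ is
the set of $i$ with $p(i) \ne \emptyset$.

\begin{definition}
An \emph{iteration} is a set $I$ of coordinates together with a sequence
$\langle \dot \q_i : i \in I \rangle$, where $\dot \q_i$ is a nice
$\p_{I_i}$-name for a complex. Here, by recursion on $\prec$, for closed $A$
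the poset $\p_A$ consists of the finite sets $p \subseteq A \times \omega_1$
such that for all $i \in A$, $p \restriction I_i$ is in $\p_{I_i}$ and forces
that $p(i) \in \dot \q_i$. It is ordered by reverse inclusion.
\end{definition}

We denote an iteration by its set of coordinates, and call it c.c.c.\ if
$\p_I$ is c.c.c. A closed subset of an iteration is again an iteration.

\begin{lemma}
Let $I$ be an iteration and let $A \subseteq I$ be closed.
\begin{enumerate}
\item Suppose that $p_0,\ldots,p_{n-1} \in \p_I$ and that for each $i$, one of
the sets $p_l(i)$ contains all the others. Then $\bigcup_l p_l \in \p_I$.
\item If $p \in \p_I$, $q \in \p_A$, and $q \le p \restriction A$, then
$p \cup q \in \p_I$. Hence $\p_A$ is a regular suborder of $\p_I$.
\item If $i \in I \setminus A$ and $I_i \subseteq A$, then
$\p_{A \cup \{ i \}}$ embeds densely into $\p_A * \dot \q_i$.
\item If $I$ is the union of a chain of closed c.c.c.\ sets, then $I$ is
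c.c.c.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $u = \bigcup_l p_l$. We check the requirement of Definition 2.1 by
induction on $i$. By the inductive hypothesis $u \restriction I_i$ is a
condition. Choose $l$ with $u(i) = p_l(i)$. Then $u \restriction I_i$ extends
$p_l \restriction I_i$, so it forces that $u(i) \in \dot \q_i$.

(2) is a special case of (1). It has the following consequence, which we use
often. Suppose that a statement about $\p_A$-names is absolute between the
extensions by $\p_A$ and by $\p_I$. If $p$ forces it, then
$p \restriction A$ forces it in $\p_A$.

(3) Use the map $p \mapsto (p \restriction A, p(i))$. Its range is dense,
because if $q \in \p_A$ forces that a given finite set is in $\dot \q_i$, then
so does $q \restriction I_i$.

(4) Given $\omega_1$ conditions, we may assume that their supports form a
$\Delta$-system. Its root lies in some member $B$ of the chain. For two of the
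conditions, $p$ and $p'$, the restrictions to $B$ have a common extension
$q \in \p_B$. By (1), $p \cup p' \cup q$ is a condition.
\end{proof}

Fix an iteration $I$. For any set $S$ of coordinates, not necessarily
contained in $I$, let
$$
X(S) = \bigcup \{ X_\xi : (\sigma,\xi) \in S \}, \qquad
I(S) = \{ j \in I : \exists i \in S \ ( j \preceq i ) \}.
$$
The set $I(S)$ is closed. An injection $\pi$ defined on a set of columns acts
on coordinates by $\pi(\sigma,\xi) = (\sigma,\pi(\xi))$. It therefore acts on
conditions, fixing the elements of $\omega_1$, and on nice names.

\begin{definition}
Coordinates $i = (\sigma,\xi)$ and $i' = (\sigma,\xi')$ in the same row are
\emph{isomorphic} if there is an increasing bijection
$\pi : X_\xi \to X_{\xi'}$ such that:
\begin{enumerate}
\item $\pi[X_\eta] = X_{\pi(\eta)}$ for all $\eta \in X_\xi$;
\item $\pi[I(\{i\})] = I(\{i'\})$;
\item $\pi(\dot \q_j) = \dot \q_{\pi(j)}$ for all $j \in I(\{i\})$.
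\end{enumerate}
This map is unique, and we denote it by $\pi_{i,i'}$. An \emph{isomorphism}
between sets of coordinates $S$ and $S'$ is a bijection
$\pi : X(S) \to X(S')$ with $\pi[S] = S'$, such that each $i \in S$ is
isomorphic to $\pi(i)$ and $\pi_{i,\pi(i)} \subseteq \pi$.
\end{definition}

If $\pi$ is an isomorphism from $S$ to $S'$, then for each $j \in I(S)$ it
maps $I_j$ onto $I_{\pi(j)}$ and carries $\dot \q_j$ to $\dot \q_{\pi(j)}$. By
induction on $\prec$, it follows that $\pi$ is an isomorphism of $\p_{I(S)}$
onto $\p_{I(S')}$. By collapsing $X_\xi$ we see that the isomorphism class of
$(\sigma,\xi)$ is coded by an element of $H(\omega_2)$. So there are at most
$\omega_2$ classes.

\begin{definition}
An iteration $I$ is \emph{coherent} if it is c.c.c.\ and the members of $I$
fall into at most $\omega_1$ isomorphism classes.
\end{definition}

A coherent iteration $I$ uses at most $\omega_1$ rows, and we let
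$\rho(I) < \omega_2$ be the least ordinal above them all. An iteration $I'$
\emph{extends} $I$ if it contains $I$ with the same names, and its other
coordinates lie in higher rows than all those of $I$. In that case $I$ is
closed in $I'$, and isomorphism of members of $I$ means the same in both. By
Lemma 2.2(4), the union of a chain of at most $\omega_1$ coherent iterations,
each extending the earlier ones, is coherent.

The next lemma is our substitute for CH.

\begin{lemma}
Let $I$ be coherent and let $T$ be a set of pairwise isomorphic coordinates.
Then the countable subsets of $I \cup T$ fall into at most $\omega_1$
isomorphism classes.
\end{lemma}

\begin{proof}
Let $S = \{ i_n : n < \omega \}$, where $i_n$ has column $\xi_n$. Record the
class of each $i_n$. For each $n$ and $k$ choose a countable $z$ with
$X_{\xi_n} \cap X_{\xi_k} = \bigcup_{\zeta \in z} X_\zeta$, and record the set
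of pairs
$$
( \ot(X_{\xi_n} \cap \zeta), \ot(X_{\xi_k} \cap \zeta) ), \qquad \zeta \in z.
$$
Only $\omega_1$ classes occur, so these order types are bounded in $\omega_2$.
By CH there are at most $\omega_1$ possible records.

Suppose that $S' = \{ i_n' : n < \omega \}$ has the same record. For $\zeta$
as above, the maps $\pi_{i_n,i_n'}$ and $\pi_{i_k,i_k'}$ send $\zeta$ to the
same ordinal $\zeta'$. So both restrict to the increasing bijection of
$X_\zeta$ onto $X_{\zeta'}$. Hence these maps agree on their common domain,
and by symmetry so do their inverses. Thus $\bigcup_n \pi_{i_n,i_n'}$ is an
isomorphism from $S$ to $S'$.
\end{proof}

We will extend a coherent iteration by first adding a whole row, without
regard to coherence, and then passing to a coherent part. The last two lemmas
of this section provide these steps.

\begin{lemma}
Let $I$ be a c.c.c.\ iteration with no row above $\rho$ and with fewer than
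$\kappa$ coordinates in row $\rho$. Let $\dot \q$ be a nice $\p_I$-name for a
c.c.c.\ complex, and let $a \in [\kappa]^{\le \omega_1}$. Then there is
$i = (\rho,\eta) \notin I$ with $a \subseteq X_\eta$ such that setting
$\dot \q_i = \dot \q$ makes $I \cup \{ i \}$ a c.c.c.\ iteration in which $I$
is closed.
\end{lemma}

\begin{proof}
Choose $\xi < \kappa$ which is not in $X_\zeta$ for any $(\rho,\zeta) \in I$.
Choose $\eta$ such that $X_\eta$ contains $\xi$, the set $a$, and the at most
$\omega_1$ columns mentioned in $\dot \q$. Then $\dot \q$ is a
$\p_{I_i}$-name, and no $j \in I$ satisfies $i \preceq j$. Now apply
Lemma 2.2(3).
\end{proof}

By enlarging $a$ we can also make any one further nice $\p_I$-name into a
$\p_{I_i}$-name. By Lemma 2.2(4) we can apply Lemma 2.6 repeatedly in a
recursion of length at most $\kappa$, taking unions at limits.

\begin{lemma}
Let $I$ be coherent, and let $I'$ be a c.c.c.\ iteration which extends $I$.
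Then $I'$ is the union of at most $\omega_2$ closed sets, each of which is a
coherent iteration extending $I$.
\end{lemma}

\begin{proof}
For $i \in I'$, let $A(i)$ consist of $I$ together with all members of $I'$
which are isomorphic to some member of $I'(\{i\})$. Then $i \in A(i)$, and
$A(i)$ meets at most $\omega_1$ classes. Suppose that $j$ is isomorphic to
$j' \in I'(\{i\})$ and $k \in I'_j$. Then $k$ is isomorphic to
$\pi_{j,j'}(k)$, which is in $I'(\{i\})$. So $A(i)$ is closed, and it is
c.c.c.\ by Lemma 2.2(2). Finally, $A(i)$ depends only on the class of $i$, and
there are at most $\omega_2$ classes.
\end{proof}

\section{Amalgamating Conditions over Countable Substructures}

Suppose that each of finitely many sets of coordinates has an isomorphic copy
in a submodel $M$. The way in which these sets overlap need not be represented
in $M$. We show that they can nevertheless be moved into $M$ together, in such
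a way that the copies of a given condition remain compatible. The condition is
not assumed to be in $M$.

\begin{proposition}
Let $I$ be an iteration, $M$ a submodel, and $r \in \p_I$. For $l < L$, where
$L$ is finite, let $S_l \in M$ be a countable set of coordinates and let
$\pi_l$ be an isomorphism from $S_l$ to some $S_l^*$. Let
$r_l = \pi_l^{-1}(r \restriction I(S_l^*))$. Suppose that
$\langle \pi_l : l < L \rangle \in Z \in M$. Then there is
$\langle \pi_l' : l < L \rangle \in Z \cap M$ such that each $\pi_l'$ is an
isomorphism from $S_l$ to some set of coordinates, and
$$
\bigcup_{l < L} \pi_l'(r_l) \in \p_I.
$$
\end{proposition}

\begin{proof}
Let $s_l$ be the finite set of columns mentioned in $r_l$. Since
$S_l \subseteq M$, Lemma 1.4 shows that for $a \in s_l$ the ordinal $a^M$ is
defined and belongs to $X(S_l)$. These finitely many ordinals are in $M$. So
by elementarity we can choose isomorphisms
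$\langle \pi_l' : l < L \rangle \in Z \cap M$ such that for all $k,l < L$,
$a \in s_k$, and $b \in s_l$,
\begin{equation*}
\pi_k'(a^M) = \pi_l'(b^M) \ \text{ iff } \ \pi_k(a^M) = \pi_l(b^M).
\tag{$*$}
\end{equation*}

We first show that $\pi_k'(a^M) = \pi_k'(a)^M$ for $a \in s_k$. The ordinal
$\zeta = \pi_k'(a^M)$ is in $M$, and $\pi_k'$ maps $X_{a^M}$ onto $X_\zeta$.
So $\pi_k'(a) \in X_\zeta$, and by Lemma 1.4, $\pi_k'(a)^M \in X_\zeta$. Let
$\eta \in X_{a^M}$ be the preimage of $\pi_k'(a)^M$. Then $\eta \in M$,
$\eta \le a^M$, and $a \in X_\eta$. Hence $\eta = a^M$, as required.

Next we claim that for $a \in s_k$ and $b \in s_l$, if
$\pi_k'(a) = \pi_l'(b)$ then $\pi_k(a) = \pi_l(b)$. By the previous paragraph,
$\pi_k'(a^M) = \pi_l'(b^M)$. Thus $\pi_k'$ and $\pi_l'$ map $X_{a^M}$ and
$X_{b^M}$ increasingly onto the same set, and they send $a$ and $b$ to the
same point. It follows that
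$$
\ot(X_{a^M} \cap a) = \ot(X_{b^M} \cap b).
$$
By $(*)$, $\pi_k$ and $\pi_l$ also map $X_{a^M}$ and $X_{b^M}$ increasingly
onto a common set. So $\pi_k(a) = \pi_l(b)$.

Each $\pi_l'(r_l)$ is a condition. Suppose that a coordinate
$(\sigma,\pi_k'(a)) = (\sigma,\pi_l'(b))$ is in the supports of both
$\pi_k'(r_k)$ and $\pi_l'(r_l)$. By the claim, both conditions take the value
$r(\sigma,\pi_k(a))$ there. So the union is a condition by Lemma 2.2(1).
\end{proof}

\section{Preassigning Colors}

A \emph{coloring} with $m$ colors is a pair
$\chi = (\langle x_\alpha : \alpha < \omega_1 \rangle,
\langle K_e : e < m \rangle)$ with the following properties. The $x_\alpha$
are distinct elements of $2^\omega$. The $K_e$ are symmetric open subsets of
$2^\omega \times 2^\omega$ which miss the diagonal. And for
$\alpha \ne \beta$, the pair $(x_\alpha,x_\beta)$ is in some $K_e$. Open and
closed sets are always given by codes. A set $H \subseteq \omega_1$ is
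\emph{$\chi$-homogeneous} if for some $e$, $(x_\alpha,x_\beta) \in K_e$ for
all distinct $\alpha, \beta \in H$.

To obtain $\OCA$ it suffices to show that for every coloring $\chi$,
$\omega_1$ is a countable union of $\chi$-homogeneous sets. For suppose that
we are given a Hausdorff topology on $\omega_1$ with base
$\langle U_n : n < \omega \rangle$, and sets $O_e$ as in $\OCA$. Let
$x_\alpha(n) = 1$ iff $\alpha \in U_n$. Let $(y,z) \in K_e$ iff $y \ne z$ and
$y(n) = z(k) = 1$ for some $n$ and $k$ with $U_n \times U_k \subseteq O_e$.
This is a coloring with the same homogeneous sets.

For a coloring $\chi$ and $f : \omega_1 \to m$, let $\q(\chi,f)$ be the set of
finite partial functions $q$ from $\omega_1$ to $\omega$ such that whenever
$\alpha \ne \beta$ and $q(\alpha) = q(\beta)$, we have $f(\alpha) = f(\beta)$
and $(x_\alpha,x_\beta) \in K_{f(\alpha)}$. Identifying
$\omega_1 \times \omega$ with $\omega_1$, this is a complex. Any ordinal can
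be added to the domain of a condition with a new value. So $\q(\chi,f)$ adds a
function from $\omega_1$ to $\omega$ whose fibers are $\chi$-homogeneous.

For the rest of the section fix a coherent iteration $I$, a number $m$, and a
set $T$ of pairwise isomorphic coordinates in row $\rho(I)$. For each
$t \in T$ fix a nice $\p_{I_t}$-name $\dot \chi_t$ for a coloring with $m$
colors, and assume that $\pi_{t,t'}(\dot \chi_t) = \dot \chi_{t'}$ for all
$t, t' \in T$. In a generic extension by $\p_I$ we write $x_{t,\alpha}$ and
$K_{t,e}$ for the components of $\chi_t$. Our goal is to find functions $f_t$
which make the product of all the posets $\q(\chi_t,f_t)$ c.c.c.

A \emph{constraint} is a triple $(S,\vec t,\dot F)$, where $S$ is a countable
subset of $I \cup T$, $\vec t = \langle t_k : k < n \rangle$ is a nonempty
finite sequence from $S \cap T$, possibly with repetitions, and $\dot F$ is a
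nice $\p_{I(S)}$-name for a closed subset of $(2^\omega)^n$. An isomorphism of
constraints is an isomorphism of their first components which respects the
other two. Each $\p_{I(S)}$ is c.c.c.\ and has size at most $\omega_1$. So by
CH and Lemma 2.5, there are at most $\omega_1$ constraints up to isomorphism.
Given a submodel $M$, a constraint is \emph{$M$-typical} if it is isomorphic
to one in $M$.

Let $G$ be generic for $\p_I$. In $V[G]$, say that
$F \subseteq (2^\omega)^n$ is \emph{$(\vec t,\vec e)$-free}, where
$\vec e \in m^n$, if there are no $y, z \in F$ with
$(y_k,z_k) \in K_{t_k,e_k}$ for all $k < n$. For closed $F$ this is a
$\Pi^1_1$ statement about the codes, so it is absolute. Since the sets
$K_{t,e}$ are open, the closure of a free set is free.

\begin{definition}
In $V[G]$, a partial function $g$ from $T \times \omega_1$ to $m$ is
\emph{$M$-safe} if the following holds for every $M$-typical constraint
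$(S,\vec t,\dot F)$. If $(t_k,\alpha_k)$ is in the domain of $g$ for all
$k < n$ and $\langle x_{t_k,\alpha_k} : k < n \rangle \in \dot F^G$, then
$\dot F^G$ is not $(\vec t,\vec e)$-free, where $e_k = g(t_k,\alpha_k)$.
\end{definition}

\begin{lemma}
Let $M$ be a submodel and $\delta = M \cap \omega_1$. In $V[G]$ there is an
$M$-safe function with domain $T \times (\omega_1 \setminus \delta)$.
\end{lemma}

\begin{proof}
A function is $M$-safe iff all of its finite restrictions are. So by
compactness it suffices to find an $M$-safe function on each finite subset of
this domain. Suppose that there is none on
$\{ (t_k,\alpha_k) : k < n \}$, where the pairs are listed without repetition.
Let $\vec t = \langle t_k : k < n \rangle$ and
$\vec x = \langle x_{t_k,\alpha_k} : k < n \rangle$.

For each $g : n \to m$, the failure of safety gives a function
$u_g : n_g \to n$, a constraint $c_g \in M$, and an isomorphism $\pi_g$ from
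$c_g$ to a constraint $(S_g^*,\vec t \circ u_g,\dot F_g^*)$, such that
\begin{equation*}
\vec x \circ u_g \in F_g^* \ \text{ and } \ F_g^* \text{ is }
(\vec t \circ u_g, g \circ u_g)\text{-free}.
\tag{$\dagger$}
\end{equation*}
Choose $r \in G$ which forces $(\dagger)$ for all $g$. For each $g$, the
statement $(\dagger)$ is absolute and involves only $\p_{I(S_g^*)}$-names.
Hence $r \restriction I(S_g^*)$ forces it.

Work in $V$. Let $Z$ be the set of all sequences
$\langle \pi_g' : g \in m^n \rangle$ for which there is $\vec t' \in T^n$ such
that each $\pi_g'$ is an isomorphism from $c_g$ to a constraint whose second
component is $\vec t' \circ u_g$. Then
$\langle \pi_g : g \in m^n \rangle \in Z \in M$. Apply Proposition 3.1. We get
$\langle \pi_g' : g \in m^n \rangle \in Z \cap M$, with a witness
$\vec t' \in M$, and a condition $r'$ which extends
$\pi_g'(\pi_g^{-1}(r \restriction I(S_g^*)))$ for every $g$.

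Let $\dot F_g' \in M$ be the image under $\pi_g'$ of the third component of
$c_g$. The isomorphism $\pi_g' \circ \pi_g^{-1}$ carries $\dot F_g^*$ to
$\dot F_g'$. It also carries $\dot \chi_{t_k}$ to $\dot \chi_{t_k'}$ for each
$k$ in the range of $u_g$.

Let $G'$ be a $V$-generic filter containing $r'$, and work in $V[G']$. For
$\vec \beta \in \omega_1^n$ write
$y(\vec \beta) = \langle x_{t_k',\beta_k} : k < n \rangle$. By the choice of
$r'$, for every $g$,
$$
y(\vec \alpha) \circ u_g \in F_g' \ \text{ and } \ F_g' \text{ is }
(\vec t' \circ u_g, g \circ u_g)\text{-free}.
$$
The set of $\vec \beta$ such that $y(\vec \beta) \circ u_g \in F_g'$ for all
$g$ is nonempty and belongs to $M[G']$. Fix such a $\vec \beta$ in $M[G']$.
Since $\p_I$ is c.c.c., $M[G'] \cap \omega_1 = \delta$. So
$\beta_k < \delta \le \alpha_k$ for all $k$. Hence we can choose
$g : n \to m$ such that for all $k < n$,
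$$
(x_{t_k',\alpha_k}, x_{t_k',\beta_k}) \in K_{t_k',g(k)}.
$$
Then $y(\vec \alpha) \circ u_g$ and $y(\vec \beta) \circ u_g$ show that $F_g'$
is not $(\vec t' \circ u_g, g \circ u_g)$-free, which is a contradiction.
\end{proof}

In $V$ fix a continuous $\in$-chain
$\langle M_\gamma : \gamma < \omega_1 \rangle$ of submodels, and let
$\delta_\gamma = M_\gamma \cap \omega_1$. By elementarity, $M_0$ contains an
$\omega_1$-sequence listing all constraints up to isomorphism. So every
constraint is $M_\gamma$-typical for all large $\gamma$. We call
$[\delta_\gamma,\delta_{\gamma+1})$ the $\gamma$th \emph{block}.

In $V[G]$ choose for each $\gamma$ an $M_\gamma$-safe function $g_\gamma$ as
in Lemma 4.2. Define $f_t(\alpha) = g_\gamma(t,\alpha)$ for $\alpha$ in the
$\gamma$th block, and $f_t(\alpha) = 0$ for $\alpha < \delta_0$.

\begin{lemma}
For every $\gamma < \omega_1$, the function
$(t,\alpha) \mapsto f_t(\alpha)$ on
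$T \times (\omega_1 \setminus \delta_\gamma)$ is $M_\gamma$-safe.
\end{lemma}

\begin{proof}
Let $(S,\vec t,\dot F)$ be $M_\gamma$-typical and $F = \dot F^G$. Suppose that
$\alpha_k \ge \delta_\gamma$ for $k < n$, and that
$\vec x = \langle x_{t_k,\alpha_k} : k < n \rangle$ is in $F$. Let
$e_k = f_{t_k}(\alpha_k)$. We show that $F$ is not $(\vec t,\vec e)$-free, by
induction on the number of blocks which contain some $\alpha_k$. Let $\gamma'$
be the index of the highest one. If it is the only one, we are done because
$g_{\gamma'}$ is $M_{\gamma'}$-safe and $M_\gamma \subseteq M_{\gamma'}$.

Otherwise let $u$ be the set of $k$ with $\alpha_k$ in the highest block, and
let $v = n \setminus u$. Fix an isomorphism $\pi$ from a constraint
$(S^0,\vec t^{\,0},\dot F^0) \in M_\gamma$ to $(S,\vec t,\dot F)$. Let
$$
F_1 = \{ y \in (2^\omega)^u : (\vec x \restriction v, y) \in F \}.
$$
The ordinals $\alpha_k$ for $k \in v$ are in $M_{\gamma'}$. So $M_{\gamma'}$
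contains a nice $\p_{I(S^0)}$-name for the section of $\dot F^0$ at
$\langle \dot x_{t_k^0,\alpha_k} : k \in v \rangle$. Applying $\pi$, we see
that $F_1$ is named by an $M_{\gamma'}$-typical constraint with second
component $\vec t \restriction u$. As $\vec x \restriction u \in F_1$, the set
$F_1$ is not $(\vec t \restriction u, \vec e \restriction u)$-free. So there
are clopen sets $U, U' \subseteq (2^\omega)^u$, both meeting $F_1$, such that
$(y_k,y_k') \in K_{t_k,e_k}$ whenever $y \in U$, $y' \in U'$, and $k \in u$.

Now let
$$
F_2 = \{ z \in (2^\omega)^v : F \text{ meets both } \{ z \} \times U
\text{ and } \{ z \} \times U' \}.
$$
By compactness, $F_2$ is closed and its code is computed absolutely from that
of $F$. The same definition can be applied to $\dot F^0$ inside $M_\gamma$. So
$F_2$ is named by an $M_\gamma$-typical constraint with second component
$\vec t \restriction v$. Also $\vec x \restriction v \in F_2$. By the
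inductive hypothesis there are $z, z' \in F_2$ with
$(z_k,z_k') \in K_{t_k,e_k}$ for all $k \in v$. Choose $y \in U$ and
$y' \in U'$ with $(z,y)$ and $(z',y')$ in $F$. These two points show that $F$
is not $(\vec t,\vec e)$-free.
\end{proof}

\begin{proposition}
There are $\p_I$-names $\dot f_t$, for $t \in T$, such that $\p_I$ forces that
the finite support product of the posets $\q(\dot \chi_t,\dot f_t)$ is c.c.c.
\end{proposition}

\begin{proof}
We show that the functions $f_t$ defined above work in $V[G]$. It suffices to
consider a product over a finite subset of $T$. We regard its conditions as
finite partial functions from $T \times \omega_1$ to $\omega$.

Suppose that $\langle q_\nu : \nu < \omega_1 \rangle$ is an antichain. We may
assume that the domains form a $\Delta$-system and that the conditions agree
on its root. We may also assume that the rest of the domain of $q_\nu$ is
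listed as $\{ (t_k,\alpha_k^\nu) : k < n \}$, where $n \ge 1$ and none of
$t_k$, $q_\nu(t_k,\alpha_k^\nu)$, and $e_k = f_{t_k}(\alpha_k^\nu)$ depends on
$\nu$. Let $y^\nu = \langle x_{t_k,\alpha_k^\nu} : k < n \rangle$.

Suppose that $k \ne l$, $t_k = t_l$, and $q_\nu$ takes the same value at the
$k$th and $l$th pairs. Then $e_k = e_l$ and
$(y_k^\nu,y_l^\nu) \in K_{t_k,e_k}$. By thinning out again, we may assume that
for each such $k$ and $l$, one basic open rectangle contained in $K_{t_k,e_k}$
contains $(y_k^\nu,y_l^\nu)$ for all $\nu$. It then contains
$(y_k^\mu,y_l^\nu)$ for all $\mu$ and $\nu$. Consequently $q_\mu \cup q_\nu$
is a condition provided that $(y_k^\mu,y_k^\nu) \in K_{t_k,e_k}$ for all
$k < n$.

It follows that $\{ y^\nu : \nu < \omega_1 \}$ is $(\vec t,\vec e)$-free, and
hence so is its closure $F$. A nice name $\dot F$ for $F$ mentions only
countably many coordinates, so it belongs to a constraint
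$(S,\vec t,\dot F)$. Choose $\gamma$ such that this constraint is
$M_\gamma$-typical, and then $\nu$ such that
$\alpha_k^\nu \ge \delta_\gamma$ for all $k < n$. Since $y^\nu \in F$, this
contradicts Lemma 4.3.
\end{proof}

\section{Forcing the Open Coloring Axiom}

The names $\dot f_t$ need not be copies of one another, so forcing with the
whole product in Proposition 4.4 could destroy coherence. By Lemma 2.7,
however, the work can be divided among $\omega_2$ coherent extensions.

\begin{proposition}
Let $I$ be coherent. There is a family $\mathcal E(I)$ of at most $\omega_2$
coherent iterations extending $I$ with the following properties.
\begin{enumerate}
\item For every $m$ and every nice $\p_I$-name $\dot \chi$ for a coloring with
$m$ colors, there is $A \in \mathcal E(I)$ such that $\p_A$ forces that
$\omega_1$ is a countable union of $\dot \chi$-homogeneous sets.
\item For every nice $\p_I$-name $\dot \q$ for a complex and every
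$\xi < \kappa$, there are $A \in \mathcal E(I)$ and
$i = (\rho(I),\eta) \in A$ with $\xi \in X_\eta$, such that $\p_A$ forces that
either $\dot \q_i = \dot \q$ or $\dot \q$ has an uncountable antichain.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho = \rho(I)$. We describe at most $\omega_2$ c.c.c.\ iterations which
extend $I$ by coordinates in row $\rho$. The family $\mathcal E(I)$ consists
of all the coherent iterations obtained from them by Lemma 2.7.

(1) Consider the pairs $(t,\dot \chi)$, where $t$ is a coordinate in row
$\rho$ and $\dot \chi$ is a nice $\p_{I_t}$-name for a coloring with some
fixed number of colors. Since $\p_I$ is c.c.c., every name as in (1) occurs in
such a pair. Call $(t,\dot \chi)$ and $(t',\dot \chi')$ equivalent if $t$ and
$t'$ are isomorphic and $\pi_{t,t'}(\dot \chi) = \dot \chi'$. The equivalence
classes are coded by elements of $H(\omega_2)$, so there are at most
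$\omega_2$ of them.

Each class has the form $\{ (t,\dot \chi_t) : t \in T \}$ and satisfies the
assumptions of Section 4. Take names $\dot f_t$ as in Proposition 4.4. Use
Lemma 2.6 repeatedly to add, for each $t \in T$, a coordinate whose iterand is
a nice $\p_I$-name for $\q(\dot \chi_t,\dot f_t)$. At each step the poset
constructed so far embeds densely into $\p_I$ followed by a finite support
subproduct of these posets. Hence the next iterand is forced to be c.c.c., and
the recursion continues. If $A$ is a closed set which contains $I$ and the
coordinate added for $t$, then by Lemma 2.2(3), $\p_A$ adds the required
partition for $\dot \chi_t$.

(2) There are $\kappa$ pairs $(\dot \q,\xi)$, since $|\p_I| \le \kappa$ and
$\kappa^{\omega_1} = \kappa$. We treat them in a recursion of length $\kappa$.
Suppose that we have built $I^*$ and the next pair is $(\dot \q,\xi)$. Choose
nice $\p_{I^*}$-names $\dot{\mathbb R}$ and $\dot D$ for which the following
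is forced. If $\dot \q$ is c.c.c., then $\dot{\mathbb R} = \dot \q$. Otherwise
$\dot{\mathbb R} = \{ \emptyset \}$ and $\dot D$ is an uncountable antichain
of $\dot \q$.

By Lemma 2.6 add a coordinate $i = (\rho,\eta)$ with iterand
$\dot{\mathbb R}$, such that $\xi \in X_\eta$ and $\dot D$ is a
$\p_{I_i^*}$-name. The statement that $\dot \q_i = \dot \q$ or $\dot D$ is an
uncountable antichain of $\dot \q$ is absolute between models with the same
$\omega_1$. So it is forced by $\p_A$ for every closed $A$ which contains $I$
and $i$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\mathbb S$ be the poset of all sequences of ordinals below $\omega_2$ of
length less than $\omega_2$, ordered by end-extension. By recursion assign a
coherent iteration $I^s$ to each $s \in \mathbb S$. Let $I^\emptyset$ be the
empty iteration. Given $I^s$, let
$\langle I^{s^\frown \nu} : \nu < \omega_2 \rangle$ list $\mathcal E(I^s)$,
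with repetitions if necessary. At limit lengths take unions.

Let $h : \omega_2 \to \omega_2$ be generic for $\mathbb S$ and let $W = V[h]$.
The poset $\mathbb S$ has size $\omega_2$, and descending sequences of length
at most $\omega_1$ in it have lower bounds. So it preserves cofinalities and
adds no $\omega_1$-sequences of elements of $V$. In $W$ let
$$
I = \bigcup_{\nu < \omega_2} I^{h \restriction \nu}.
$$
This is an iteration, and Lemma 2.2 applies to it in $W$. Each
$I^{h \restriction \nu}$ is still c.c.c.\ in $W$, so $\p_I$ is c.c.c. Let $G$
be generic for $\p_I$ over $W$. Then $W[G]$ has the same cofinalities as $V$.
Since $|\p_I| \le \kappa$ and $\kappa^{\omega_1} = \kappa$ in $W$, we have
$2^{\omega_1} \le \kappa$ in $W[G]$.

A nice $\p_I$-name for a subset of $\omega_1$ has size at most $\omega_1$. So
it belongs to $V$ and is a nice $\p_{I^s}$-name for some initial segment $s$
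of $h$. Moreover, if it is forced to be a complex, or a coloring with $m$
colors, then by absoluteness $\p_{I^{s'}}$ forces the same over $V$ for every
$s' \supseteq s$.

Let $\chi$ be a coloring in $W[G]$, and choose such a name and such an $s$ for
it. By Proposition 5.1(1), it is dense below $s$ to find $s'$ such that
$\p_{I^{s'}}$ forces that $\omega_1$ is a countable union of
$\dot \chi$-homogeneous sets. Some initial segment of $h$ has this property.
Hence $\OCA$ holds in $W[G]$.

Next, in $W[G]$ let $Q$ be a c.c.c.\ poset on a subset of $\omega_1$, and let
$\mathcal D$ be a family of fewer than $\kappa$ dense subsets of $Q$. We may
assume that for all $p, q \in Q$, $\mathcal D$ contains the dense set
$D_{p,q}$ of conditions which either extend both $p$ and $q$ or are
incompatible with one of them. Let $\q$ be the complex of finite subsets of
$Q$ which have a lower bound. Then $\q$ is c.c.c., and for each
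$D \in \mathcal D$, the members of $\q$ which meet $D$ are dense in $\q$.

Choose in $W$ a closed set $A \subseteq I$ of size less than $\kappa$ such
that $\q$ and all members of $\mathcal D$ have $\p_A$-names. Fix
$\xi \in \kappa \setminus X(A)$. By Proposition 5.1(2) and the genericity of
$h$, there is $i = (\rho,\eta) \in I$ with $\xi \in X_\eta$ such that either
$\dot \q_i^G = \q$ or $\q$ has an uncountable antichain. The second
alternative is false. Also $i \notin A$, because $\xi \in X_\eta$. So by
Lemma 2.2(3), applied to the closed set $A \cup I_i$, the coordinate $i$ adds
a filter on $\q$ which is generic over $W[G \cap \p_{A \cup I_i}]$.

Let $H$ be the union of that filter. Then $H$ meets every member of
$\mathcal D$, and every finite subset of $H$ has a lower bound in $Q$. For
$p, q \in H$, any element of $H \cap D_{p,q}$ extends both $p$ and $q$. So the
upward closure of $H$ is a filter on $Q$, as required.

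Since $\kappa \ge \omega_2$, and $\MA_{\omega_1}$ is equivalent to its
restriction to posets of size at most $\omega_1$, we have $\MA_{\omega_1}$.
Taking $Q$ to be Cohen forcing shows that $2^\omega \ge \kappa$. Therefore
$2^\omega = 2^{\omega_1} = \kappa$.
\end{proof}

It remains to see that no other value of the continuum is possible. We now
drop our standing assumptions. The argument combines a routine diagonalization
with Sierpi\'nski's argument on covering a square by functions, whose
connection with continuous colorings appears in \cite{GKKS}.

\begin{proposition}
$\OCA$ implies that $\cf(2^\omega) \ge \omega_2$.
\end{proposition}

\begin{proof}
For distinct points $(x,y)$ and $(x',y')$ of $2^\omega \times 2^\omega$, let
$n$ be least such that $(x(n),y(n)) \ne (x'(n),y'(n))$. Put the pair in $O_0$
if $x(n) \ne x'(n)$, and in $O_1$ otherwise. Both sets are open, so the
closure of a homogeneous set is homogeneous. A set which is homogeneous for
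$O_0$ has at most one point on each vertical line, and one which is
homogeneous for $O_1$ has at most one point on each horizontal line.

Suppose that $\cf(2^\omega) = \omega_1$. We claim that
$2^\omega \times 2^\omega$ is not covered by $\lambda$ closed homogeneous sets
for any infinite $\lambda < 2^\omega$. If $2^\omega = \omega_1$, this follows
from the Baire category theorem. Otherwise $2^\omega$ is a limit cardinal, so
$\lambda^+ < 2^\omega$. Fix $Y \subseteq 2^\omega$ of size $\lambda^+$. Choose
$x$ such that none of the given sets which are homogeneous for $O_1$ meets
$\{ x \} \times Y$. The remaining sets contain at most $\lambda$ points of
$\{ x \} \times Y$, which proves the claim.

Write the family of closed homogeneous sets as an increasing union of families
$\mathcal H_\nu$, for $\nu < \omega_1$, each of size less than $2^\omega$.
Since singletons are homogeneous, the claim lets us choose distinct points
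$z_\nu \notin \bigcup \mathcal H_\nu$. Every homogeneous subset of
$\{ z_\nu : \nu < \omega_1 \}$ is countable, because its closure belongs to
some $\mathcal H_\nu$. Hence $\OCA$ fails.
\end{proof}

\end{document}
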